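\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumerate,hyperref}

\newcommand\bC{\mathbb{C}}
\newcommand\bN{\mathbb{N}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bG{\mathbf{G}}
\newcommand\fg{\mathfrak{g}}
\newcommand\OO{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter{\form}{\langle}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

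\begin{document}
\title[Arithmeticity of groups generated by parabolic elements]{Arithmeticity of groups generated by parabolic elements with small algebraic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{M\"obius groups, thin groups, $S$--arithmetic groups, unipotent elements}
\subjclass[2020]{Primary: 22E40, 20H10; Secondary: 20E05, 20G30, 30F40}

\begin{abstract}
For $q\in\bC$, let $G_q$ be the group generated by
\[a=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad b_q=\begin{pmatrix}1&q\\0&1\end{pmatrix}.\]
We prove that if $\alpha\ne0$ is rational or quadratic, then for a set of denominators $r\in\bN$ of natural density $1$ the group $G_{\alpha/r}$ is a higher rank $S$--arithmetic lattice and satisfies a relation of bounded syllable length. The rational case answers a question of Kim and Koberda. For $\alpha$ of any degree, arithmeticity holds for all multiples of some $r$.

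These are instances of a theorem about all $\bQ$--simple groups. If a finitely generated Zariski dense group of rational points contains a transvection, an Eichler transformation or a similar unipotent element, then adjoining an $r$--th root of this one element gives an $S$--arithmetic group for almost all $r$. The underlying criterion replaces the horospherical lattices of the classical arithmeticity theorems by a non-cyclic subgroup of a single unipotent line. For instance, a finitely generated Zariski dense subgroup of $\SO(n,1;\bQ)$ containing $\mathrm{BS}(1,m)$, with $m\ge2$, is $S$--arithmetic.
\end{abstract}

\maketitle

\section{Introduction}
A complex number $q$ determines the two matrices
\[a=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad b_q=\begin{pmatrix}1&q\\0&1\end{pmatrix}\]
and the group $G_q=\form{a,b_q}\le\SL_2(\bC)$. Ping--pong shows that $G_q$ is free when $q$ is real and $|q|\ge4$~\cite{Sanov,Brenner}. Following a question of Lyndon and Ullman~\cite{LU}, Kim and Koberda~\cite{KK} conjectured that no other nonzero rational $q$ gives a free group. They tested this on the families $s/r$, where the numerator $s$ is fixed and $r$ varies.

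A much stronger expectation lies behind that conjecture. Brody, Fisher, Mj and van Limbeek~\cite{BFMvL} showed that under the Greenberg--Shalom hypothesis on commensurators, irreducible discrete subgroups of products of real and $p$--adic simple groups, with at least one $p$--adic factor, are lattices. If $q$ is an algebraic non-integer none of whose conjugates gives a discrete group, then $G_q$ should therefore fail to be free because it is \emph{arithmetic}. This paper proves unconditional statements of this kind, for the groups $G_q$ and for thin groups in every dimension.

\subsection{Main results}
As in~\cite{KK}, we call $q$ an \emph{$\ell$--step relation number} if some word
\[b_q^{m_1}a^{m_2}\cdots b_q^{m_{2j+1}},\qquad 0\le j\le\ell,\quad m_i\in\bZ\setminus\{0\},\]
is lower triangular. The group $G_q$ is then not free of rank two.

\begin{defn}
Let $q\ne0$ be algebraic. Let $S$ consist of the archimedean places of $\bQ(q)$ and the finite places $v$ with $|q|_v>1$, and let $\OO_S$ be the ring of $S$--integers. We say that $q$ is \emph{arithmetic} if $\#S\ge2$ and $G_q$ has finite index in $\SL_2(\OO_S)$.
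\end{defn}

For such a number, $G_q$ is an irreducible lattice of higher rank. So it is finitely presented, and each of its noncentral normal subgroups has finite index.

\begin{thm}\label{t:two}
Let $\alpha$ be a nonzero algebraic number.
\begin{enumerate}
\item There is an $r_0\in\bN$ such that $\alpha/r$ is arithmetic for every positive multiple $r$ of $r_0$.
\item If $\alpha$ has degree at most two, then the set of $r\in\bN$ for which $\alpha/r$ is arithmetic has natural density $1$, and it contains a power of each integer $m\ge2$.
\item The set of $r\in\bN$ for which $\alpha/r$ is an $\ell$--step relation number has natural density $1$, where $\ell=1$ if $\alpha$ is rational and $\ell=7$ if $\alpha$ is quadratic.
\end{enumerate}
\end{thm}

For an integer $s>27$, Kim and Koberda found a lower bound of about $15/s$ for the density of those $r$ for which $s/r$ is a $2$--step relation number. They asked whether the density is $1$~\cite[Question 1.6]{KK}. Part (3) says that it is.

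The group $G_{\alpha/r}$ is conjugate to $\form{G_\alpha,a^{1/r}}$. Theorem~\ref{t:two} thus concerns the effect of adjoining a root of one parabolic element to a group which may be very thin. In this form, it has little to do with $\SL_2$.

Let $\bG$ be a connected, simply connected, almost $\bQ$--simple algebraic group with Lie algebra $\fg$.

\begin{defn}\label{d:type}
A nonzero $X\in\fg(\bQ)$ has \emph{type $k$} if $(\ad X)^3=0$ and if, for some Cartan subalgebra of $\fg(\bC)$, we have
\[X=e_1+\cdots+e_k,\]
where the $e_i$ are root vectors for pairwise orthogonal long roots. We then say that $u=\exp X$ has type $k$ as well, and we write $u^{t}=\exp(tX)$ for $t\in\bQ$.
\end{defn}

A root is \emph{long} if it has maximal length within its simple factor. When $k\le2$, the condition $(\ad X)^3=0$ is automatic.

\begin{exmp}\label{e:type}
\begin{enumerate}
\item In $\SL_n(\bQ)$ and $\Sp_{2g}(\bQ)$, an element $u\ne1$ with $(u-1)^2=0$ has type equal to the rank of $u-1$. Transvections have type $1$.
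\item If $\bG=\Res_{K/\bQ}\SL_2$, then every nontrivial unipotent element of $\bG(\bQ)=\SL_2(K)$ has type $[K:\bQ]$.
\item An Eichler transformation of a rational quadratic form has type at most $2$. Indeed, its logarithm is $e\wedge x$ with $e$ isotropic and $x\perp e$. In dimension at least four, a non-isotropic $x$ is the sum of a hyperbolic pair in $e^\perp\otimes\bC$, and this gives the roots $\varepsilon_1\pm\varepsilon_2$. In the remaining cases the type is $1$. In signature $(n,1)$, all unipotent elements are of this kind.
\end{enumerate}
\end{exmp}

\begin{thm}\label{t:roots}
Let $\Gamma\le\bG(\bQ)$ be finitely generated and Zariski dense, and let $u\in\Gamma$ have type $k$. Put
\[D=\{r\in\bN\mid \form{\Gamma,u^{1/r}}\text{ is an $S$--arithmetic group of higher rank}\}.\]
\begin{enumerate}
\item The set $D$ is nonempty and closed under taking multiples.
\item If $k\le2$, then $D$ meets every unbounded sequence $r_1\mid r_2\mid r_3\mid\cdots$, and $D$ has natural density $1$.
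\end{enumerate}
\end{thm}

Here $S$ may depend on $r$. Part (2) applies, for example, to every finitely generated Zariski dense subgroup of $\Sp_{2g}(\bZ)$ containing a Picard--Lefschetz transvection. The theorem rests on the following criterion.

\begin{thm}\label{t:line}
Let $\Delta\le\bG(\bQ)$ be Zariski dense, let $X\in\fg(\bQ)$ have type $k$, and put
\[A=\{t\in\bQ\mid\exp(tX)\in\Delta\}.\]
Assume that $k\le2$ and $A$ is not cyclic, or that $k$ is arbitrary and $A=\bQ$. Then $\Delta$ contains a finite index subgroup of $\bG(\bZ[1/d])$ for some integer $d\ge2$.
\end{thm}

The trivial group counts as cyclic. For $k\le2$ the hypothesis on $A$ is necessary as well as sufficient, since the conclusion forces $A\supseteq m\bZ[1/d]$ for some $m\ge1$. In real hyperbolic geometry, the criterion takes a purely group theoretic form.

\begin{cor}\label{c:BS}
Let $f$ be a rational quadratic form of signature $(n,1)$, where $n\ge2$, and let $\Delta\le\SO(f,\bQ)$ be finitely generated and Zariski dense. Suppose that $u\in\Delta$ has infinite order, and that $u^i$ and $u^j$ are conjugate in $\Delta$ for some integers with $|i|\ne|j|$. Then $\Delta$ is an $S$--arithmetic group of higher rank.
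\end{cor}

These results fall short of the conjectures recalled above. We do not show that the set of exceptional denominators is finite, and for $k\ge3$ we obtain only positive lower density.

\begin{que}
If $\alpha$ is a cubic irrational, is $\alpha/r$ arithmetic for almost all $r\in\bN$?
\end{que}

\subsection{Notes and references}
The history of the freeness problem is described in~\cite{KK}. More recent families of non-free rational parameters appear in~\cite{Smilga,BTWZZ,JangYi}. Detinko, Flannery and Hulpke~\cite{DFH} verified $S$--arithmeticity for many rational parameters by computer. Nyberg-Brodda~\cite{NB} conjectured that $G_{s/p}$ is a specific congruence subgroup when $p$ is prime and $0<s/p<4$, and proved this for $s\le4$ and in some cases for $s=5$. For general algebraic parameters, the closest statement known to us is the conditional one in~\cite{BFMvL}.

By work of Vaserstein~\cite{Vaserstein,Liehl}, Raghunathan~\cite{Raghunathan} and Venkataramana~\cite{Venky94}, lattices in two opposite horospherical subgroups generate an arithmetic group in higher rank. Oh~\cite{Oh} and Benoist--Miquel~\cite{BM} treat discrete groups containing such lattices. All of these results start from a full horospherical lattice, which in $\SO(n,1)$ has $n-1$ independent directions. Theorem~\ref{t:line} starts from one direction.

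Our way of passing from a small subgroup to a horospherical lattice, by means of the Bruhat decomposition and a torus, follows Venkataramana~\cite{Venky87} and Sharma--Venkataramana~\cite{SV}. For $k=1$ and $A=\bZ[1/d]$, Theorem~\ref{t:line} is close to their arguments. Groups generated by two full rational root subgroups were studied by Bashkirov~\cite{Bashkirov}. When the algebra is a field, the case $A=\bQ$ of Proposition~\ref{p:two} should be credited to him, and with it the substance of Theorem~\ref{t:two}~(1). The main new point is the case $k=2$. There, two unipotent lines supply only half of the directions that Vaserstein's theorem requires.

\subsection{General strategy and intuition}
A three letter word in $a$ and $b_q$ is triangular when $q$ is a difference of two unit fractions; see~\cite[Lemma 3.1]{KK}. We observe that every non-cyclic subgroup of $\bQ$ contains such a difference. This settles the rational case.

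If $\alpha$ is quadratic, we take the word which is triangular at the \emph{trace} of $\alpha$, and we evaluate it at $\alpha$ itself. Its corner entry is no longer zero, but it is a rational multiple of the norm of $\alpha$. The group therefore contains two parabolic elements with a rational parameter, and the rational case provides a dilation fixing the cusp of $a$. Comparing this dilation with its mirror image gives a parabolic element at that cusp in a second direction.

In a general group $\bG$, two generic conjugates of an element of type $k$ behave like $a$ and $b_\alpha$, with $\alpha$ of degree at most $k$. Each generic element of $\Delta$ thus contributes some unipotent directions and a dilation. By Zariski density, these contributions fill out a horospherical subgroup.

\section{Notation and terminology}
Over any commutative ring, we put
\[L(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad U(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix}.\]
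Conjugation by $\diag(1,r)$ carries $L(1/r)$ to $a$ and $U(\alpha)$ to $b_{\alpha/r}$.

Write $\bG=\Res_{K/\bQ}\bG'$, where $K$ is a number field and $\bG'$ is absolutely almost simple. Let $S$ be a finite set of places of $K$ containing the archimedean ones. A subgroup of $\bG(\bQ)=\bG'(K)$ is \emph{$S$--arithmetic} if it is commensurable with $\bG'(\OO_S)$. It has \emph{higher rank} if $\sum_{v\in S}\operatorname{rank}_{K_v}\bG'\ge2$. A subgroup of $\SO(f,\bQ)$ is $S$--arithmetic if it is commensurable with the image of such a subgroup of $\Spin(f)(\bQ)$. Our reference for finite generation, strong approximation and other standard facts is~\cite{PR}.

In all of our theorems $\bG(\bQ)$ contains a nontrivial unipotent element. \emph{We therefore assume throughout that $\bG$ is $\bQ$--isotropic.} Fix a $\bQ$--embedding $\bG\le\GL_n$. For $d\ge2$, the group $\bG(\bZ[1/d])$ is then $S$--arithmetic of higher rank.

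Given $d$ and a $\bQ$--subgroup $N\le\bG$, we let $N[m]$ denote the group of elements of $N(\bZ[1/d])$ which are congruent to $1$ modulo $m\bZ[1/d]$.

\begin{rem}\label{r:poly}
Let $F$ be a polynomial in the matrix entries which has rational coefficients and vanishes at the identity. Clearing denominators, we see that for each $m$ there is an $m'$ with $F(\bG[m'])\subseteq m\bZ[1/d]$.
\end{rem}

\begin{thm}[\cite{Vaserstein,Liehl,Raghunathan,Venky94}]\label{t:RV}
Let $d\ge2$ and $m\ge1$, and let $N_0^\pm$ be the unipotent radicals of two opposite minimal parabolic $\bQ$--subgroups of $\bG$. Then $N_0^+[m]$ and $N_0^-[m]$ generate a finite index subgroup of $\bG(\bZ[1/d])$.
\end{thm}

The next two lemmas are known; compare~\cite{BM} and~\cite{LZ}. We include the short proofs.

\begin{lem}\label{l:RV}
Theorem~\ref{t:RV} also holds for the unipotent radicals $N^\pm$ of any two opposite proper parabolic $\bQ$--subgroups $P^\pm$.
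\end{lem}
\begin{proof}
Put $M=P^+\cap P^-$ and $\Lambda=\form{N^+[m],N^-[m]}$. The group $M[m]$ normalizes $\Lambda$. Choose opposite minimal parabolic $\bQ$--subgroups inside $P^\pm$ whose unipotent radicals are $N_0^\pm=N^\pm\rtimes(N_0^\pm\cap M)$. By Remark~\ref{r:poly}, applied to the two projections of this decomposition, $\Lambda M[m]$ contains $N_0^\pm[m']$ for some $m'$. So $\Lambda M[m]$ has finite index in $\bG(\bZ[1/d])$. By Margulis' normal subgroup theorem~\cite[Chapter VIII]{Margulis}, its infinite normal subgroup $\Lambda$ has finite index as well.
\end{proof}

\begin{lem}\label{l:over}
Let $\Delta\le\bG'(K)$ be finitely generated, and suppose that $\Delta$ contains an $S_0$--arithmetic subgroup. Let $S$ be the union of $S_0$ with the set of places $v$ for which $\Delta$ is unbounded in $\bG'(K_v)$. Then $\Delta$ is $S$--arithmetic.
\end{lem}
\begin{proof}
We have $\Delta\le\bG'(\OO_v)$ for all but finitely many $v$. Hence $S$ is finite, and $\Delta'=\Delta\cap\bG'(\OO_S)$ has finite index in $\Delta$. Let $C$ be the closure of $\Delta'$ in $\prod_{v\in S\setminus S_0}\bG'(K_v)$. It is open, by strong approximation.

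The projection of $C$ to each factor is open and unbounded, so it is the whole factor by a theorem of Tits~\cite{Prasad}. The intersection of $C$ with that factor is then open and normal in it, so it is again the whole factor. Thus $\Delta'$ is dense in the product, and
\[\bG'(\OO_S)=\Delta'\cdot\bG'(\OO_{S_0}).\]
Since $\Delta'$ contains a finite index subgroup of $\bG'(\OO_{S_0})$, it has finite index in $\bG'(\OO_S)$.
\end{proof}

\section{Families of algebraic relation numbers}\label{s:two}
\emph{In this section, $E=\bQ[\alpha]$ is a finite dimensional $\bQ$--algebra generated by a unit $\alpha$, and $A$ is a subgroup of $\bQ$ containing $1$.} We do not require $E$ to be a field. Put
\[\Theta(A,\alpha)=\form{L(x),\,U(x\alpha)\mid x\in A}\le\SL_2(E).\]

\begin{prop}\label{p:two}
Assume that $\dim E\le2$ and $A$ is not cyclic, or that $A=\bQ$. Then the following hold.
\begin{enumerate}
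\item For some integer $d\ge2$ and some $\gamma\in E$, we have
\[\begin{pmatrix}1/d&0\\ \gamma&d\end{pmatrix}\in\Theta(A,\alpha).\]
\item The group $\{\xi\in E\mid L(\xi)\in\Theta(A,\alpha)\}$ spans $E$ over $\bQ$.
\end{enumerate}
\end{prop}

The three subsections below treat the three cases.

\subsection{On rational parameters}

\begin{lem}\label{l:egypt}
Every non-cyclic subgroup $B\le\bQ$ contains a number
\[\frac1e-\frac1{ed},\]
where $d\ge2$ and $e\ge1$ are integers.
\end{lem}
\begin{proof}
Finitely generated subgroups of $\bQ$ are cyclic, so $B$ contains a strictly increasing infinite chain of nontrivial cyclic groups. Write their positive generators as $s_j/r_j$ in lowest terms. Then $s_{j+1}\mid s_j$ and $r_j\mid r_{j+1}$. After discarding finitely many terms, all $s_j$ equal one integer $s$, and the $r_j$ are strictly increasing and prime to $s$.

Choose $i<j$ with $r_i\equiv r_j\pmod s$, and put $d=r_j/r_i$. Then $d\ge2$ and $d\equiv1\pmod s$, and $s/d=r_i(s/r_j)$ belongs to $B$. Take $e=(d-1)/s$.
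\end{proof}

\begin{lem}\label{l:word}
Suppose that $A$ is not cyclic, and let $\tau\in\bQ^\times$. There exist a nonzero $x\in A$ and integers $d\ge2$ and $e\ge1$ such that the matrix
\[W_\tau(z):=U(-ez)\,L(x)\,U(edz)\]
satisfies
\[W_\tau(z)=\begin{pmatrix}1-exz&e^2dx\cdot z(\tau-z)\\x&1+edxz\end{pmatrix},\qquad
W_\tau(\tau)=\begin{pmatrix}1/d&0\\x&d\end{pmatrix}.\]
\end{lem}
\begin{proof}
Lemma~\ref{l:egypt}, applied to $\tau A$, gives $x$, $d$ and $e$ with $edx\tau=d-1$. Substitute $y'=-ez$ and $y=edz$ in the identity
\[U(y')L(x)U(y)=\begin{pmatrix}1+xy'&y+y'+xyy'\\x&1+xy\end{pmatrix}.\qedhere\]
\end{proof}

If $\dim E=1$, the matrix $W_\alpha(\alpha)$ proves part (1) of Proposition~\ref{p:two}, and part (2) is trivial.

\subsection{On quadratic parameters}\label{ss:quad}
Suppose that $\dim E=2$ and that $A$ is not cyclic. Write
\[\alpha(\tau-\alpha)=\nu,\qquad \tau,\nu\in\bQ.\]
Since $\alpha$ is a unit and $\alpha\notin\bQ$, we have $\nu\ne0$. Define an element of $\Theta(A,\alpha)$ by
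\[w=\begin{pmatrix}*&c\\ *&\delta\end{pmatrix}:=
\begin{cases}W_\tau(\alpha)&\text{if }\tau\ne0,\\ U(\alpha)&\text{if }\tau=0.\end{cases}\]
In the first case, $c=e^2dx\nu$ is a nonzero rational number and $\delta=1+edx\alpha$ is not rational. In the second case, $c=\alpha$, $c^2=-\nu$ and $\delta=1$. Either way,
\[c^2\in\bQ^\times\quad\text{and}\quad\beta:=\delta/c\notin\bQ.\]
For every $y$, we compute
\begin{equation}\label{eq:conj}
wL(y)w^{-1}=1+y\begin{pmatrix}c\\ \delta\end{pmatrix}\begin{pmatrix}\delta&-c\end{pmatrix}
=L(\beta)\,U(-c^2y)\,L(-\beta).
\end{equation}

Now apply Lemma~\ref{l:word} a second time, with $c^2$ in place of $\tau$, and call the resulting numbers $x_1$, $d_1$ and $e_1$. By \eqref{eq:conj}, the element
\begin{equation}\label{eq:h}
h:=wL(e_1)w^{-1}\cdot L(x_1)\cdot wL(-e_1d_1)w^{-1}
\end{equation}
of $\Theta(A,\alpha)$ satisfies
\[h=L(\beta)\,W_{c^2}(c^2)\,L(-\beta)=\begin{pmatrix}1/d_1&0\\ \gamma&d_1\end{pmatrix},\qquad
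\gamma=x_1+(d_1^{-1}-d_1)\beta.\]
This proves part (1). Note that $\gamma\notin\bQ$.

Conjugation by $J=\diag(1,-1)$ inverts each generator of $\Theta(A,\alpha)$, so it preserves this group. Hence $\Theta(A,\alpha)$ contains
\[h\cdot(JhJ^{-1})^{-1}=\begin{pmatrix}1/d_1&0\\ \gamma&d_1\end{pmatrix}\begin{pmatrix}d_1&0\\ \gamma&1/d_1\end{pmatrix}=L(2d_1\gamma).\]
As $1$ and $2d_1\gamma$ span $E$, part (2) follows.

\subsection{On parameters of arbitrary degree}
Suppose that $A=\bQ$, and put $n=\dim E$. Let $V$ be the affine space of pairs $(p_1,p_2)$ of polynomials in $z$ of degree at most $n$ with $p_1(0)=1$. For nonzero rational numbers $m_1,\dots,m_{2n+1}$, we have
\begin{equation}\label{eq:euclid}
(1,0)\,U(m_1z)L(m_2)\cdots U(m_{2n+1}z)=(p_1,zp_2)
\end{equation}
with $(p_1,p_2)\in V$. Indeed, the letters act by $p_2\mapsto p_2+mp_1$ and $p_1\mapsto p_1+mzp_2$, and the successive pairs of degrees are $(0,0),(1,0),(1,1),\dots,(n,n)$.

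The Euclidean algorithm reverses this process, by recovering each $m_i$ as a quotient of leading coefficients. It succeeds whenever none of these coefficients vanishes. This is a Zariski open condition on $(p_1,p_2)$, and it holds for the pairs in \eqref{eq:euclid}. So all rational points of a nonempty Zariski open subset of $V$ arise from \eqref{eq:euclid}.

Since $\alpha$ is a unit, the map $(p_1,p_2)\mapsto(p_1(\alpha),\alpha p_2(\alpha))$ is an affine surjection from $V$ onto the $\bQ$--vector space $E^2$. The orbit $(1,0)\Theta(\bQ,\alpha)$ therefore contains a nonempty subset $O\subseteq E^2$ which is Zariski open over $\bQ$.

Let $\lambda\in E^\times$, and choose $v\in O\cap\lambda^{-1}O$. Write $v=(1,0)g_1$ and $\lambda v=(1,0)g_2$ with $g_1,g_2\in\Theta(\bQ,\alpha)$. Then $(1,0)g_1g_2^{-1}=(\lambda^{-1},0)$, so that
\[g_1g_2^{-1}=\begin{pmatrix}\lambda^{-1}&0\\ *&\lambda\end{pmatrix}.\]
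Taking $\lambda=2$ gives part (1). This matrix conjugates $L(1)$ to $L(\lambda^2)$. The squares of units span $E$, because $4t\xi=(t+\xi)^2-(t-\xi)^2$ and $t\pm\xi$ are units for large $t\in\bN$. This gives part (2), and Proposition~\ref{p:two} is proved.\qed

\section{A single unipotent line}
We now prove Theorem~\ref{t:line}. After rescaling $X$, we may assume that $1\in A$.

\subsection{The grading}
Let $\rho_i$ be the root corresponding to $e_i$ in Definition~\ref{d:type}, and let $(e_i,h_i,f_i)$ be the associated $\mathfrak{sl}_2$--triple. The sum and the difference of two orthogonal long roots are not roots, so these triples commute with one another. Since $\rho_i$ is long,
\begin{equation}\label{eq:long}
|\rho(h_i)|\le1\quad\text{for every root }\rho\ne\pm\rho_i.
\end{equation}
For $k\le2$, it follows that the eigenvalues of $\ad(\sum h_i)$ lie in $[-2,2]$. This is why the condition $(\ad X)^3=0$ is then automatic.

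By the Jacobson--Morozov theorem, $X$ belongs to an $\mathfrak{sl}_2$--triple $(X,H,X^-)$ in $\fg(\bQ)$. Any two triples through $X$ are conjugate over $\bC$ by an element centralizing $X$~\cite[Chapter 3]{CM}. Changing the Cartan subalgebra, we may thus assume that
\[X=\sum e_i,\qquad H=\sum h_i,\qquad X^-=\sum f_i.\]
The eigenspaces of $\ad H$ are defined over $\bQ$, and since $(\ad X)^3=0$ they give
\[\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2.\]
By the representation theory of $\mathfrak{sl}_2$, we have $[\fg_0,X]=\fg_2$, and the map $(\ad X)^2\colon\fg_{-2}\to\fg_2$ is bijective.

Let $P$ be the parabolic $\bQ$--subgroup with Lie algebra $\fg_0\oplus\fg_1\oplus\fg_2$, and let $N$ be its unipotent radical. Then $P$ normalizes $\fg_2$, and $N$ centralizes it. The rational triple defines a $\bQ$--homomorphism $\SL_2\to\bG$. From it we obtain a $\bQ$--cocharacter $\psi$ such that $\Ad\psi(t)$ is multiplication by $t^j$ on $\fg_j$, and an element $w_0\in\bG(\bQ)$ which exchanges $\fg_j$ and $\fg_{-j}$.

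\subsection{Generic pairs}
The first lemma is a form of the spectral theorem for Jordan algebras. Let $Z\le\bG(\bC)$ be the centralizer of $(X,H,X^-)$.

\begin{lem}\label{l:spectral}
There is a nonempty Zariski open set $\Omega\subseteq\fg_{-2}(\bC)$, each point of which is $Z$--conjugate to $\sum\alpha_if_i$ for some $\alpha_1,\dots,\alpha_k\in\bC^\times$.
\end{lem}
\begin{proof}
Regard $\fg(\bC)$ as a module over the $k$ commuting copies of $\mathfrak{sl}_2$. Its weights $(n_1,\dots,n_k)$ satisfy $\sum n_i\le2$, and the set of weights is invariant under changes of sign. Hence $\sum|n_i|\le2$. So each irreducible summand is trivial, or is isomorphic to $V_i$, to $\operatorname{Sym}^2V_i$, or to $V_i\otimes V_j$ with $i\ne j$. Here $V_i$ is the standard module of the $i$--th copy, with basis $v^+$ and $v^-=f_iv^+$.

By \eqref{eq:long}, the only summand isomorphic to $\operatorname{Sym}^2V_i$ is the span of $e_i,h_i,f_i$. Therefore $\fg_{-2}(\bC)$ is spanned by the $f_i$, together with the vectors $v^-\otimes v^-$ of the summands $V_i\otimes V_j$. In such a summand, the vector
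\[\sigma=v^+\otimes v^--v^-\otimes v^+\]
lies in the Lie algebra of $Z$, and
\[\Bigl[\sum\nolimits_l\alpha_lf_l,\,\sigma\Bigr]=(\alpha_i-\alpha_j)\,v^-\otimes v^-.\]
The map $Z\times(\bC^\times)^k\to\fg_{-2}(\bC)$ given by $(z,\alpha)\mapsto\Ad(z)\sum\alpha_if_i$ thus has surjective differential at $(1,\alpha)$ when the $\alpha_i$ are distinct. Its image contains a nonempty Zariski open set.
\end{proof}

\begin{lem}\label{l:pair}
Let $Y\in\Omega\cap\fg_{-2}(\bQ)$, and let $\Theta_Y$ be the group generated by $\exp(AX)$ and $\exp(AY)$.
\begin{enumerate}
\item The group $\Theta_Y$ contains $\exp(\xi)\psi(d)$ for some $\xi\in\fg_2(\bQ)$ and some integer $d\ge2$.
\item The $\bQ$--span of $\{\xi\in\fg_2(\bQ)\mid\exp\xi\in\Theta_Y\}$ contains $(\ad X)^2Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Conjugating the triples $(e_i,h_i,f_i)$ by an element of $Z$ does not change $X$ or $H$. So we may assume that $Y=\sum\alpha_if_i$. Regard $\alpha=(\alpha_1,\dots,\alpha_k)$ as an element of the ring $\bC^k$, and put $E=\bQ[\alpha]\subseteq\bC^k$. Define an injective $\bC$--linear map by $\iota(x)=\sum x_ie_i$ for $x\in\bC^k$. The triples give a homomorphism $\varphi\colon\SL_2(\bC^k)\to\bG(\bC)$ such that, for $x\in\bC^k$ and $t\in\bQ^\times$,
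\[\varphi(L(x))=\exp\iota(x),\quad \varphi(U(t\alpha))=\exp(tY),\quad \varphi(\diag(t^{-1},t))=\psi(t).\]

The operator $R=\frac12\ad[X,Y]=\frac12\sum\alpha_i\ad h_i$ is defined over $\bQ$, and $Re_i=\alpha_ie_i$. For each rational polynomial $p$, we get
\[\iota(p(\alpha))=p(R)X\in\fg_2(\bQ).\]
Thus $\iota(E)$ is a space of rational vectors contained in the $k$--dimensional complex space $\iota(\bC^k)$. It follows that $\dim_\bQ E\le k$. Since $\alpha$ is not a zero divisor, it is a unit of $E$.

We have $\Theta_Y=\varphi(\Theta(A,\alpha))$ and $\iota(\alpha)=RX=-\frac12(\ad X)^2Y$. Both claims now follow from Proposition~\ref{p:two}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:line}}
The cell $Nw_0P$ is Zariski open in $\bG$, and multiplication identifies it with $N\times P$ over $\bQ$. For $g=n_gw_0p_g$ in this cell, put $Y_g=\Ad(w_0p_g)X\in\fg_{-2}$. Then
\[\Ad(g)X=\Ad(n_g)Y_g,\qquad X=\Ad(n_g)X.\]
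Since $[\fg_0,X]=\fg_2$, the map $g\mapsto(n_g,Y_g)$ from $Nw_0P$ to $N\times\fg_{-2}$ is dominant. Let
\[\Sigma=\{g\in\Delta\cap Nw_0P\mid Y_g\in\Omega\}.\]
As $\Delta$ is Zariski dense, the pairs $(n_g,Y_g)$ with $g\in\Sigma$ are Zariski dense in $N\times\fg_{-2}$. For each $g\in\Sigma$ we have
\[n_g\Theta_{Y_g}n_g^{-1}\le\Delta.\]

\emph{Step 1: the group $\Lambda_2=\{\xi\in\fg_2(\bQ)\mid\exp\xi\in\Delta\}$ spans $\fg_2(\bQ)$.}
Recall that $n_g$ centralizes $\fg_2$. By Lemma~\ref{l:pair}~(2), the span of $\Lambda_2$ contains $(\ad X)^2Y_g$ for all $g\in\Sigma$. The vectors $Y_g$ span $\fg_{-2}$, and $(\ad X)^2$ maps $\fg_{-2}$ onto $\fg_2$.

\emph{Step 2: the image of $\Delta\cap N$ in $N/\exp\fg_2\cong\fg_1$ spans $\fg_1(\bQ)$.}
By Lemma~\ref{l:pair}~(1), for each $g\in\Sigma$ the group $\Delta$ contains an element
\[h_g=n_g\exp(\xi_g)\psi(d_g)n_g^{-1},\qquad\xi_g\in\fg_2(\bQ),\quad d_g\ge2.\]
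Write $\bar n$ for the image of $n\in N$ in $\fg_1$. The group $N\rtimes\psi(\GL_1)$ acts on $\fg_1$, with $n\psi(t)$ acting by $\eta\mapsto\bar n+t\eta$. In this action $h_g$ is the homothety with ratio $d_g\ne1$ and center $\bar n_g$. The commutator $[h_g,h_{g'}]$ lies in $\Delta\cap N$, and it acts as the translation by a nonzero rational multiple of $\bar n_g-\bar n_{g'}$. These differences span $\fg_1$, because the $n_g$ are Zariski dense in $N$.

\emph{Step 3: a congruence subgroup of $N$.}
Fix $g\in\Sigma$ and put $d=d_g$. Then
\[h_g=n\psi(d)n^{-1},\qquad\text{where } n=n_g\exp\bigl(\xi_g/(1-d^2)\bigr)\in N(\bQ).\]
Replace $\Delta$ by $n^{-1}\Delta n$. This preserves the conclusions of Steps 1 and 2. It does not affect the conclusion of the theorem either, since $\bG(\bQ)$ commensurates $\bG(\bZ[1/d])$. We now have $\psi(d)\in\Delta$.

Suppose that $\exp(\eta+\xi)\in\Delta$, with $\eta\in\fg_1(\bQ)$ and $\xi\in\fg_2(\bQ)$. By Step 1 there is an integer $l\ge1$ with $l\xi\in\Lambda_2$, and then $\exp(l\eta)\in\Delta$. Together with Step 2, this gives a list $\eta_1,\dots,\eta_s$, consisting of a basis of $\fg_1(\bQ)$ followed by a basis of $\fg_2(\bQ)$, such that each $\exp\eta_i$ lies in $\Delta$. Conjugating by powers of $\psi(d)$, we find that
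\[\exp(\bZ[1/d]\,\eta_i)\subseteq\Delta\quad\text{for all }i.\]
The map $(t_1,\dots,t_s)\mapsto\exp(t_1\eta_1)\cdots\exp(t_s\eta_s)$ is a $\bQ$--isomorphism of varieties from affine space onto $N$. Applying Remark~\ref{r:poly} to its inverse, we obtain $N[m]\le\Delta$ for some $m$.

\emph{Step 4: conclusion.}
Choose $\delta\in\Delta\cap Nw_0P$. The parabolic subgroup $\delta P\delta^{-1}$ is opposite to $P$, and its unipotent radical is $N^-=\delta N\delta^{-1}$. By Remark~\ref{r:poly}, the subgroup $\delta N[m]\delta^{-1}$ of $\Delta$ contains $N^-[m']$ for some multiple $m'$ of $m$. Lemma~\ref{l:RV} shows that $\Delta$ contains a finite index subgroup of $\bG(\bZ[1/d])$.\qed

\begin{proof}[Proof of Corollary~\ref{c:BS}]
Both $i$ and $j$ are nonzero, since $u$ has infinite order. There is a permutation $\pi$ of the eigenvalues of $u$, counted with multiplicity, such that $\lambda^i=\pi(\lambda)^j$. If $l$ is the order of $\pi$, then $\lambda^{i^l}=\lambda^{j^l}$. So all eigenvalues are roots of unity, and some positive power of $u$ equals $\exp X$ with $X\ne0$ nilpotent and rational. The conjugating element multiplies $X$ by $j/i$. Hence $\Delta$ contains $\exp((j/i)^lX)$ for all $l\in\bZ$, and these exponents generate a non-cyclic subgroup of $\bQ$.

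The group $\bG=\Spin(f)$ is almost simple over the reals, hence over $\bQ$. Let $\widetilde\Delta$ be the preimage of $\Delta$ in $\bG(\bQ)$. Its image in $\Delta$ is the kernel of the spinor norm, which has finite index because $\Delta$ is finitely generated. So $\widetilde\Delta$ is finitely generated and Zariski dense. It contains the unipotent lifts of the elements found above, and $X$ has type at most $2$ by Example~\ref{e:type}~(3). Apply Theorem~\ref{t:line} and Lemma~\ref{l:over}.
\end{proof}

\section{Density of denominators}
It remains to pass from non-cyclic subgroups of $\bQ$ to individual denominators. Call an unbounded sequence of positive integers $r_1\mid r_2\mid\cdots$ a \emph{chain}. For any chain, the group $\bigcup_jr_j^{-1}\bZ$ is not cyclic.

\begin{lem}\label{l:density}
If $D\subseteq\bN$ is closed under taking multiples and meets every chain, then $D$ has natural density $1$.
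\end{lem}
\begin{proof}
Give $\widehat\bZ$ its Haar probability measure. The events $p\widehat\bZ$, for $p$ prime, are independent, and $\sum1/p=\infty$. So almost every $z\in\widehat\bZ$ is divisible by infinitely many primes $p_1<p_2<\cdots$. The products $p_1\cdots p_j$ form a chain, and hence $z\in r\widehat\bZ$ for some $r\in D$.

Given $\varepsilon>0$, there is therefore a finite set $F\subseteq D$ such that $\bigcup_{r\in F}r\widehat\bZ$ has measure greater than $1-\varepsilon$. This measure is the natural density of the periodic set $\bigcup_{r\in F}r\bN$, which is contained in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:roots}]
By Lemma~\ref{l:over}, the set $D$ is closed under taking multiples. Let $(r_j)$ be an arbitrary chain if $k\le2$, and let $r_j=j!$ otherwise. The increasing union
\[\Delta=\bigcup\nolimits_j\form{\Gamma,u^{1/r_j}}\]
satisfies the hypothesis of Theorem~\ref{t:line}. So it contains a finite index subgroup of $\bG(\bZ[1/d])$ for some $d\ge2$. This subgroup is finitely generated, and thus lies in $\form{\Gamma,u^{1/r_j}}$ for some $j$. By Lemma~\ref{l:over} we have $r_j\in D$. Lemma~\ref{l:density} completes the proof.
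\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Let $K=\bQ(\alpha)$ and $\bG=\Res_{K/\bQ}\SL_2$. Put $X=\log a$ and $Y=\log b_\alpha$. Repeated brackets with $[X,Y]$ show that the $\bQ$--Lie algebra generated by $X$ and $Y$ contains $\alpha^jX$ and $\alpha^jY$ for all $j\ge0$. So it equals $\mathfrak{sl}_2(K)$, and $G_\alpha$ is Zariski dense in $\bG$. The element $a$ has type $[K:\bQ]$.

Apply Theorem~\ref{t:roots} with $\Gamma=G_\alpha$ and $u=a$. Let $r\in D$ and $q=\alpha/r$. The group $G_q$ is conjugate to $\form{G_\alpha,a^{1/r}}$ under $\GL_2(\bQ)$, so it is $S$--arithmetic with $\#S\ge2$. The finite places in $S$ are those at which $G_q$ is unbounded. Since $G_q\le\SL_2(\bZ[q])$ and $ab_q$ has trace $2+q$, these are the places with $|q|_v>1$. Hence $q$ is arithmetic. This proves (1) and (2), the last assertion of (2) coming from the chain $r_j=m^j$.

For (3), let $(r_j)$ be a chain and put $A=\bigcup_jr_j^{-1}\bZ$. If $\alpha$ is rational, then $W_\alpha(\alpha)$ is a lower triangular word with $3$ syllables. If $\alpha$ is quadratic, then \eqref{eq:h} is a lower triangular word with $7$ or $15$ syllables. In each of these words, nontrivial letters from $U(\alpha\bZ)$ and $L(A)$ alternate, and the first and last letters lie in $U(\alpha\bZ)$. For large $j$, all the letters from $L(A)$ are powers of $L(1/r_j)$. Conjugating by $\diag(1,r_j)$, we see that $\alpha/r_j$ is an $\ell$--step relation number, with $\ell=1$ or $\ell=7$ respectively.

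The set of denominators in (3) thus meets every chain. It is closed under taking multiples, because $b_q=(b_{q/m})^m$. By Lemma~\ref{l:density}, it has natural density $1$.
\end{proof}

\end{document}
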